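\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The Geometric Lemma and the Price of Denoising on Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Milman and Szarek conjectured that a polytope with $e^k$ vertices which can be covered by $e^k$ unit balls contains no ball of radius $1/2$ once its dimension is much larger than $k$. We disprove this Geometric Lemma and find the true threshold: the largest possible dimension is of order $k\log^2k$. The same analysis shows how closely an efficient estimator can approach the minimax risk of Gaussian denoising on a polytope with $N$ given vertices, a model that includes $\ell_1$-constrained regression with an arbitrary design. A deterministic polynomial-time estimator is within a factor $(\log\log N)^{1+o(1)}$ of the minimax risk on every such polytope. Under a bipartite planted clique conjecture no constant factor is possible, and under a quantitative form of it the factor is at least of order $\log\log N$. Both lower bounds come from the flow polytope of one tree. Both upper bounds come from a Maurey sample that is halved repeatedly and quantized without bias.
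\end{abstract}

\section{Introduction}

Two quantities measure the size of a convex body at a given scale. Its metric entropy counts the balls needed to cover it, and governs the minimax risk of estimating one of its points from Gaussian noise \cite{neykov23}. Its local Gaussian width measures how well a small piece of it can fit the noise, and governs the risk of least squares \cite{chatterjee}. For general bodies the width can be far larger than the entropy suggests, because a small ball of high dimension is cheap to cover and yet very wide. A polytope with few vertices cannot simply contain such a ball, since it must build the ball from long vertices, and these create entropy.

Milman and Szarek \cite{ms} conjectured that this reasoning loses nothing. Let $K\subset\R^n$ be the convex hull of at most $e^k$ points, and suppose that $e^k$ translates of the unit ball $B$ cover $K$. Their \emph{Geometric Lemma} asserts that $K$ cannot contain $\frac12B$ when $k$ is much smaller than $n$. In its quantitative form it asserts that $K\cap B$ has Gaussian width $O(\sqrt k)$. They proved the statement up to a power of $\log k$, and to our knowledge it has been open since.

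Statistics has a parallel question. The minimax rate under a bounded convex constraint is known, but the estimator that attains it searches exponentially large nets, and it was left open whether an efficient estimator can do as well \cite{neykov23}. A polytope given by its vertices is a basic test case. It covers convex aggregation over any dictionary and $\ell_1$-constrained regression with any design. Wang \cite{wang} recently found an efficient minimax estimator for the flow polytopes of trees, and showed that least squares can lose a factor $(\log N)^{2/5}$ on them.

We answer both questions, using the coded cover from that work as the main tool for the lower bounds. The geometric answer is unconditional and sharp up to constants. The statistical answer is sharp up to a factor $\sqrt{\log\log\log N}$, and its negative half rests on a planted clique hypothesis.

\subsection{Our Results}

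Write $w(A):=\E\sup_{x\in A}\ip Zx$ for the Gaussian width of a set $A$, where $Z$ is a standard Gaussian vector. Theorem~\ref{thm:geo}, proved in Section~\ref{sec:geo}, shows that under the hypotheses of Milman and Szarek
\[
w(K\cap B)\ \le\ C\sqrt k\,\log k ,
\]
and that the logarithm is necessary. For every $\delta>0$, some admissible $K$ contains $(1-\delta)B$ in a dimension of order $k\log^2k$. Both forms of the conjecture are therefore false.

Now let $K\subset\R^d$ be the convex hull of $N$ given points. We observe $Y=\theta+\sigma Z$ with $\theta\in K$, and write
\[
R^*(K,\sigma):=\inf_{\widehat\theta}\ \sup_{\theta\in K}\E|\widehat\theta(Y)-\theta|^2
\]
for the minimax risk in Euclidean norm. An estimator receives the points, $\sigma$ and $Y$. We say that it has \emph{ratio} $\varrho(N)$ if its worst-case risk is at most $\varrho(N)R^*(K,\sigma)$ for every list of $N$ points and every $\sigma$.

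Theorem~\ref{thm:est}, proved in Section~\ref{sec:est}, gives a deterministic polynomial-time estimator of ratio
\[
O\bigl(\log\log N\cdot\sqrt{\log\log\log N}\bigr).
\]
For $K=XB_1^p$, the image of the $\ell_1$ ball under a design matrix $X$, the loss is the prediction error and $N=2p$. The benchmark is then the minimax risk of that particular design, and no condition on $X$ is needed.

Theorem~\ref{thm:hard}, proved in Section~\ref{sec:hard}, shows that the double logarithm cannot be avoided, even for bodies of the form $XB_1^p$. The bipartite planted clique conjecture excludes a bounded ratio in polynomial time. A quantitative form of it excludes ratio $c\log\log N$. These bounds apply to estimators with arbitrary output in $\R^d$.

\subsection{Technical Overview}

The lower bounds use a tree whose level $j$ has $2^{m_j}$ nodes, with $m_j$ growing geometrically, and whose nodes at that level have weight $k/\sqrt{m_j}$. The cover of \cite{wang} calls a node heavy when it carries mass above $m_j/k$, and charges $m_j$ for describing it. Heavy nodes share one unit of mass, so their charges total $O(k)$ however many levels there are. The Gaussian width has no such sharing: a greedy descent gains about $k$ at every level. There is room for about $\log k$ levels, and a Gaussian projection turns the excess width into a ball of high dimension.

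The upper bounds look for a cheap \emph{unbiased} description of each point $\theta$ of the polytope. An average of a few random vertices is unbiased and cheap, but noisy. Rounding to a net is accurate, but biased. We combine the two. Doubling the sample changes its average by a vector with a symmetric law, so rounding that change by an odd map creates no bias. Each doubling costs one net, and logarithmically many doublings remove the noise.

The minimax risk controls only local entropy, so global nets are not available for estimation. Ruzsa's covering argument supplies a substitute, a cover by a few translates of half the body plus a small ball. This step costs the extra square root. The estimator is least squares over a thinned set of vertices, with a subspace of low dimension left unconstrained.

For hardness we hide a spike at each level of the tree. The spikes span few dimensions, so they hardly change the minimax risk, but their total energy exceeds it by a factor proportional to the number of levels. The data correlate only weakly with the nodes that carry a spike, and the other nodes of the level mask that correlation. We can then replace the levels, one at a time, by planted clique instances.

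\subsection{Related Work}

The closest work is \cite{wang}. We take from it the heavy--light cover with charges proportional to the level entropy, and the principle that detail beyond the information budget should be discarded. Its width bound for least squares contains a factor $\log\log n$ from a sum over levels, and Lemma~\ref{lem:widths} shows that such a factor really occurs. The heavy--light method goes back to Lifshits \cite{lifshits} and Lifshits and Linde \cite{ll}. They showed that hulls of trees avoid the logarithm that Gao \cite{gao} found in the entropy of general convex hulls. Our counterexample rests on the observation that the local width does not avoid it.

The Geometric Lemma was proposed as a route to the duality of entropy numbers when one space is a Hilbert space. Artstein, Milman and Szarek \cite{ams} later proved that duality without it. Our upper bound uses Maurey's sampling \cite{pisier}. Repeated halving of a sample is familiar from discrepancy theory \cite{cm}, and the offset form of the width is from \cite{lrs}. Bellec \cite{bellec} bounds local widths of polytopes in terms of the number and length of the vertices, without an entropy hypothesis.

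Minimax rates for $\ell_1$-constrained regression are known under conditions on the design \cite{rwy}. Neykov gives efficient near-optimal estimators for certain type-2 bodies \cite{neykovtype} and for balls of symmetric norms \cite{neykovsym}. These classes neither contain nor are contained in ours. Earlier computational lower bounds for regression \cite{zwj,gvv} concern exactly sparse coefficients, which form a nonconvex set. In our hard instances the constraint is convex and projection onto it is easy. Our reduction borrows the conversion of bits to Gaussians and the random rotation from \cite{mw,bbh}.

\section{The Offset Width and the Tree Body}

Logarithms are natural, and $c,C$ denote positive universal constants that may vary between occurrences. We write $\cN(A,\eps)$ for the least number of balls of radius $\eps$ that cover $A$. A set is \emph{$\delta$-separated} if its pairwise distances exceed $\delta$, and $\cM(A,\delta)$ is the largest size of a $\delta$-separated subset of $A$.

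We use three standard Gaussian facts.
\begin{enumerate}
\item[(G1)] A $\lambda$-Lipschitz function of a standard Gaussian vector exceeds its mean by $u$ with probability at most $e^{-u^2/(2\lambda^2)}$.
\item[(G2)] The expected maximum of $m$ standard Gaussians is at most $\sqrt{2\log m}$. If they are independent, it is $(1-o(1))\sqrt{2\log m}$ as $m\to\infty$.
\item[(G3)] (Chevet and Gordon \cite{gordon}.) If $A\subseteq\rho B$ is compact and $G$ is a standard Gaussian matrix with $n$ rows, then
\[
\E\max_{x\in A}|Gx|\le w(A)+\rho\sqrt n,\qquad
\E\min_{|u|=1}\max_{x\in A}\ip u{Gx}\ge w(A)-\rho\sqrt n .
\]
\end{enumerate}

\subsection{The Offset Width}

For $a>0$ define
\[
f_a(A):=\E\sup_{x\in A}\Bigl(\ip Zx-\frac{|x|^2}{2a}\Bigr).
\]
This is nondecreasing in $a$ and in $A$, and
\begin{equation}\label{eq:local}
w(A\cap\rho B)\le f_a(A)+\frac{\rho^2}{2a}.
\end{equation}

\begin{lemma}[Offset calculus]\label{lem:offset}
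\leavevmode
\begin{enumerate}
\item If $S$ is finite and $Q$ is symmetric, convex and compact, then $f_a(S+Q)\le a\log\#S+f_a(2Q)$.
\item If $\cC$ is closed and convex, then the projection $\widehat\theta$ of $\theta+Z$ onto $\cC$ satisfies
\[
\E|\widehat\theta-\theta|^2\le8\dist^2(\theta,\cC)+4f_1(\cC-\cC).
\]
\item If $K\subseteq E+A$ with $E$ a subspace, then $R^*(K,1)\le\dim E+2\eps^2+8\log\cN(A,\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part (1).} Let $x_s$ be the point of least norm in $s+Q$. Every $x\in s+Q$ has $x-x_s\in2Q$ and $|x|^2\ge|x_s|^2+|x-x_s|^2$. Hence $f_a(S+Q)\le f_a(\{x_s:s\in S\})+f_a(2Q)$. Since $\E\exp(\ip Zx/a-|x|^2/(2a^2))=1$ for every $x$, Jensen's inequality bounds the first term by $a\log\#S$.

\emph{Part (2).} Let $\Pi$ be the projection onto $\cC$, and put $\bar\theta:=\Pi\theta$ and $\Delta:=\Pi(\bar\theta+Z)-\bar\theta$. As $\Pi$ is $1$-Lipschitz, $|\widehat\theta-\theta|\le2|\theta-\bar\theta|+|\Delta|$. Optimality of the projection gives $|\Delta|^2\le\ip Z\Delta$, so $|\Delta|^2\le2(\ip Z\Delta-|\Delta|^2/2)$. Finally $\Delta\in\cC-\cC$.

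\emph{Part (3).} Let $P$ project onto $E^\perp$, and let $h:=\log\cN(A,\eps)$. Estimate $(I-P)\theta$ by $(I-P)Y$, at cost $\dim E$. Estimate $P\theta$ by the projected center $\widehat y$ nearest to $PY$. Comparison with a center within $\eps$ of $P\theta$ gives $\E|\widehat y-P\theta|^2\le\eps^2+2\E\ip Z{\widehat y-P\theta}$. By part (1) with $a=2$ and $Q=\{0\}$, the last term is at most $4h+\frac12\E|\widehat y-P\theta|^2$.
\end{proof}

Long directions will be removed by a subspace of nearly maximal volume, as in the barycentric spanners of \cite{ak}. Let $T$ be finite and symmetric. A \emph{$p$-spanner} of $T$ is the span of linearly independent $t_1,\dots,t_p\in T$ such that no exchange of one $t_i$ for another element of $T$ more than doubles the volume of their parallelotope. If $T$ spans at most $p$ dimensions, its spanner is its span. For rational $T$, repeated exchanges find a spanner in polynomial time, because the nonzero Gram determinants have polynomial bit length.

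\begin{lemma}[Spanners]\label{lem:spanner}
Let $E$ be a $p$-spanner of $T$, and suppose that $r:=\max_{t\in T}\dist(t,E)>0$. Then $\conv T$ contains a centered ball of dimension at least $(p+1)/2$ and radius $r/(3\sqrt{p+1})$.
\end{lemma}

\begin{proof}
Let $t_{p+1}$ attain $r$, and let $M$ be the matrix with columns $t_1,\dots,t_{p+1}$. Let $h_i$ be the distance from $t_i$ to the span of the other columns. The $(p+1)$-dimensional volume equals $h_i$ times the volume of those other columns, so the spanner property gives $h_i\ge r/2$. The singular values of $M$ therefore satisfy
\[
\sum_is_i^{-2}=\operatorname{tr}(M^\top M)^{-1}=\sum_ih_i^{-2}\le\frac{4(p+1)}{r^2}.
\]
At least half of them are thus at least $r/3$. The set $\conv T$ contains $MB_1^{p+1}$, which contains $MB/\sqrt{p+1}$.
\end{proof}

\subsection{The Tree Body}\label{sec:tree}

Fix a real $k\ge2$ and integers $b\ge2$, $J\ge1$ and $m_0$ with $2^{m_0}\ge2k$. Put
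\[
m_j:=b^jm_0,\qquad r_j:=\frac k{\sqrt{m_j}}\qquad(0\le j\le J).
\]
Take a forest with $2^{m_j}$ nodes at level $j$, in which each node of level $j-1$ has $2^{m_j-m_{j-1}}$ children. For a leaf $u$ let $v_j(u)$ be its ancestor at level $j$. With one coordinate vector $e_v$ for each node, the \emph{tree body} is
\[
K_0:=\conv\{\pm t_u:\ u\text{ a leaf}\},\qquad t_u:=\sum_{j=0}^Jr_je_{v_j(u)} .
\]
It is a weighted and symmetrized flow polytope. The next lemma is the coded cover of \cite{wang}, in the simple form that this forest allows. Its bound does not depend on $J$.

\begin{lemma}[Coded cover]\label{lem:cover}
$\cN(K_0,2\sqrt k)\le e^{5k}$.
\end{lemma}

\begin{proof}
Let $x=\sum_u\beta_ut_u$ with $\sum_u|\beta_u|\le1$. Let $\mu_v$ be the sum of $|\beta_u|$ over the leaves below $v$, so that $|x_v|\le r_j\mu_v$ at level $j$. A node $v$ at level $j$ has \emph{charge} $m(v):=m_j$. It is \emph{heavy} if $\mu_v>m_j/k$, and \emph{light} otherwise. The parent of a heavy node is heavy.

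\emph{Heavy nodes.} The heavy nodes without a heavy child have disjoint subtrees, so their charges total at most $k$. Every heavy node lies on the root path of one of them, and the charges along a root path total at most twice the last one. Hence all heavy charges total at most $2k$.

\emph{Light nodes.} On the path to a leaf $u$, the light nodes are those from some level $\tau(u)$ onward. Each of them has mass at most $m_{\tau(u)}/k$. Therefore
\[
\sum_{v\text{ light}}x_v^2\le\sum_u|\beta_u|\sum_{j\ge\tau(u)}r_j^2\mu_{v_j(u)}
\le\sum_u|\beta_u|\sum_{j\ge\tau(u)}\frac{k\,m_{\tau(u)}}{m_j}\le2k .
\]

\emph{Counting.} Set the light coordinates to zero. Round each heavy coordinate toward zero to a multiple $z_v\sqrt{m(v)}$, where $z_v$ is an integer with $|z_v|\le k$. The total squared error is at most $4k$. The result is determined by the pairs $(v,z_v)$ with $z_v\ne0$, and level $j$ offers at most $2k\cdot2^{m_j}\le4^{m_j}$ such pairs. The number of sets of pairs with total charge at most $2k$ is at most
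\[
8^{2k}\prod_j(1+8^{-m_j})^{4^{m_j}}\le8^{2k}\exp\Bigl(\sum_j2^{-m_j}\Bigr)\le e^{5k}.\qedhere
\]
\end{proof}

The width, in contrast, grows linearly in $J$, and almost all of it is present at the scale of the cover.

\begin{lemma}[Widths]\label{lem:widths}
Let $\beta:=\sqrt{2\log2}$ and $W:=\beta(J+1)k\sqrt{1+1/m_0}$. Then $w(K_0)\le W$, and
\[
w(K_0\cap\sqrt kB)\ge(1-o(1))\,\beta Jk\sqrt{1-1/b}\qquad\text{as }m_0\to\infty .
\]
\end{lemma}

\begin{proof}
By (G2), level $j$ contributes at most $r_j\sqrt{2\log2^{m_j+1}}$ to $w(K_0)$, which gives the upper bound.

For the lower bound, descend from each of the $2^{m_0}$ roots, always moving to the child $v$ with the largest $Z_v$. Let $x$ be the average of the resulting vectors $t_u$. Their supports are disjoint, so $|x|^2=2^{-m_0}\sum_jr_j^2\le2k^2\,2^{-m_0}\le k$. At level $j\ge1$ each descent takes the maximum of $2^{(1-1/b)m_j}$ fresh Gaussians. By (G2), that level contributes $(1-o(1))\beta k\sqrt{1-1/b}$ to $\E\ip Zx$. Level $0$ contributes zero.
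\end{proof}

\begin{lemma}[Gaussian images]\label{lem:image}
Let $G$ be a standard Gaussian matrix with $n$ rows and one column for each node. With probability at least $1-2e^{-2k}$, both of the following hold.
\begin{enumerate}
\item $GK_0$ is covered by $e^{5k}$ balls of radius $W+2\sqrt{kn}+8k$.
\item $GK_0$ contains the centered ball of radius $w(K_0\cap\sqrt kB)-\sqrt{kn}-2k$, if this is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=K_0\cap(x+2\sqrt kB)$ be a piece of the cover in Lemma~\ref{lem:cover}. Then $w(Q-x)\le W$. The quantity $\max_{y\in Q}|G(y-x)|$ is $2\sqrt k$-Lipschitz in $G$, and by (G3) its mean is at most $W+2\sqrt{kn}$. It exceeds its mean by $8k$ with probability at most $e^{-8k}$. A union bound over the pieces gives (1).

For (2), apply (G3) and (G1) to $A=K_0\cap\sqrt kB$. Except with probability $e^{-2k}$, the support function of the convex set $GA$ is at least the stated radius in every direction.
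\end{proof}

\section{The Geometric Lemma}\label{sec:geo}

\begin{theorem}[Sharp Geometric Lemma]\label{thm:geo}
Let $k\ge2$, and let $K\subset\R^n$ be the convex hull of at most $e^k$ points, with $\cN(K,1)\le e^k$. Then
\[
w(K\cap(x+B))\le C\sqrt k\,\log k\qquad\text{for every }x\in\R^n .
\]
In particular, if $K$ contains a ball of radius $\frac12$, then $n\le Ck\log^2k$.

Conversely, for each $\delta\in(0,1)$ there is $c_\delta>0$ such that, for all sufficiently large $k$, some symmetric $K$ satisfying both hypotheses contains $(1-\delta)B$ in a dimension $n\ge c_\delta k\log^2k$.
\end{theorem}

\subsection{The Halving Bound}

The next proposition drives both upper bounds of the paper. This section needs only the case $\eta=0$.

\begin{prop}[Halving]\label{prop:halving}
Let $T$ be finite and symmetric, with $L:=\conv T\subseteq rB$. Suppose that $L\subseteq X+\eta L+\eps B$ for a finite set $X$ and some $\eta\ge0$. Then, for all integers $q,J\ge1$ and all $a>0$,
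\[
f_a(L)\le a\bigl(q\log\#T+J\log(3\#X)\bigr)+\frac1{2a}\Bigl(J\eps^2+\frac{r^2}{q2^J}\Bigr)+f_a(2J\eta L).
\]
\end{prop}

\begin{proof}
\emph{An odd decomposition.} Write each $y\in L$ as $y=x(y)+c(y)+e(y)$, with
\[
x(y)\in X':=X\cup(-X)\cup\{0\},\qquad c(y)\in\eta L,\qquad|e(y)|\le\eps .
\]
Choose the decomposition for one point of each pair $\{y,-y\}$, negate it for the other, and take all three parts zero at $y=0$. The three maps are then odd.

\emph{The sample.} Fix $\theta\in L$. Draw independent points of $T$ from a distribution with mean $\theta$. Let $U_j$ be the average of the first $q2^j$ of them, and let $U_j'$ be the average of the next $q2^j$. Then
\[
D_j:=U_{j+1}-U_j=\tfrac12(U_j'-U_j)\in L .
\]
Exchanging these two blocks preserves the law of the sample. For $j<J$ the exchange changes the sign of $D_j$, and it fixes $U_J$ and every $D_i$ with $i>j$. Since $e$ is odd, $e(D_j)$ has mean zero. For the same reason it is orthogonal in $L^2$ to $U_J-\theta$ and to every $e(D_i)$ with $i>j$.

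\emph{An unbiased description.} Put
\[
V:=U_J-\sum_{j<J}e(D_j)=U_0+\sum_{j<J}x(D_j)+\sum_{j<J}c(D_j).
\]
The first expression gives $\E V=\theta$ and
\[
\E|V-\theta|^2\le v:=J\eps^2+\frac{r^2}{q2^J}.
\]
The second gives $V\in S+J\eta L$, where $S$ consists of all sums of an average of $q$ points of $T$ and $J$ points of $X'$. The set $S$ does not depend on $\theta$, and $\#S\le(\#T)^q(3\#X)^J$.

\emph{Conclusion.} For every fixed vector $z$,
\[
\ip z\theta-\frac{|\theta|^2}{2a}
=\E\Bigl[\ip zV-\frac{|V|^2}{2a}\Bigr]+\frac{\E|V-\theta|^2}{2a}
\le\sup_{y\in S+J\eta L}\Bigl(\ip zy-\frac{|y|^2}{2a}\Bigr)+\frac v{2a}.
\]
Take the supremum over $\theta$, average over $z=Z$, and apply Lemma~\ref{lem:offset}(1).
\end{proof}

\subsection{The Two Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
\emph{Upper bound.} Let $T$ be the set of differences of the given points, and let $L:=K-K=\conv T$. Then $\#T\le e^{2k}$ and $\cN(L,2)\le e^{2k}$. A translate of $K\cap(x+B)$ lies in $L\cap2B$, so it suffices to bound the width of this set.

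Let $E$ be a $p$-spanner of $T$ with $p:=\lceil6k\rceil$, and let $P$ project onto $E^\perp$. Covering a ball of radius $6$ and dimension at least $3k$ takes at least $3^{3k}>e^{2k}$ balls of radius $2$. So $L$ contains no such ball, and Lemma~\ref{lem:spanner} gives $PL\subseteq C\sqrt kB$.

Apply Proposition~\ref{prop:halving} to $PT$ with $\eta=0$, $\eps=2$, $q=1$, $J=\lceil\log_2k\rceil$ and $a=k^{-1/2}$. It gives $f_a(PL)\le CJ\sqrt k$. By \eqref{eq:local},
\[
w(L\cap2B)\le2\sqrt p+w(PL\cap2B)\le2\sqrt p+f_a(PL)+2\sqrt k\le C\sqrt k\log k .
\]
The bound on $n$ follows because a ball of radius $\frac12$ in $\R^n$ has width at least $\sqrt n/4$.

\emph{Lower bound.} Choose $b$ with $\sqrt{1-1/b}\ge1-\delta/2$. Take $m_0:=\lceil\log_2(2k)\rceil$, and let $J$ be the largest integer with $m_J\le k$. Then $J\sim\log k/\log b$ as $k\to\infty$. Set $n:=\lfloor(\delta/10)^2J^2k\rfloor$.

By Lemmas~\ref{lem:widths} and~\ref{lem:image}, some realization of $GK_0\subset\R^n$ is covered by $e^{5k}$ balls of radius $\rho_+$ and contains $\rho_-B$, where
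\[
\frac{\rho_+}{Jk}\le\beta+\frac\delta5+o(1),\qquad
\frac{\rho_-}{Jk}\ge\beta\Bigl(1-\frac\delta2\Bigr)-\frac\delta{10}-o(1).
\]
Since $\beta>1$, these bounds give $\rho_-\ge(1-\delta)\rho_+$ for large $k$. The body $GK_0/\rho_+$ has at most $2^{m_J+1}\le e^{5k}$ vertices. It thus satisfies both hypotheses with $5k$ in place of $k$, and rescaling $k$ finishes the proof.
\end{proof}

\section{Efficient Estimation}\label{sec:est}

Running time is measured in the Turing model. The vertices and $\sigma$ are rational, and $Y$ is read to polynomially many bits.

\begin{theorem}[Efficient estimation]\label{thm:est}
There is a deterministic polynomial-time estimator $\widehat\theta$ such that, for the convex hull $K$ of any $N$ given points and every $\sigma>0$,
\[
\sup_{\theta\in K}\E|\widehat\theta-\theta|^2\le C\Lambda\sqrt{\log\Lambda}\;R^*(K,\sigma),
\]
where $\Lambda:=\log\bigl(16+\min\{\log N,\ R^*(K,\sigma)/\sigma^2\}\bigr)$.
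\end{theorem}

By scaling we take $\sigma=1$, and we write $R^*(K)$ for $R^*(K,1)$.

\subsection{From Risk to Doubling}

For an integer $k\ge1$, call a symmetric compact convex set $L$ \emph{$k$-doubling} if
\[
L\subseteq X+\tfrac12L+\sqrt kB\qquad\text{for some }X\text{ with }\#X\le e^k .
\]
The property survives increasing $k$, and it passes to orthogonal projections of $L$.

\begin{lemma}[Risk implies doubling]\label{lem:ruzsa}
If $K$ is compact and convex, then $K-K$ is $k$-doubling for every integer $k\ge C_0(1+R^*(K))$, where $C_0:=2052$.
\end{lemma}

\begin{proof}
Put $\kappa:=1+R^*(K)$, $\rho:=16\sqrt\kappa$ and $L:=K-K$.

\emph{Local packings.} Suppose that $M$ points of $K$ lie in a ball of radius $\rho$ and are $\rho/5$-separated. Their pairwise Kullback--Leibler divergences are at most $2\rho^2$. By Fano's inequality \cite{tsybakov}, every test between them errs with average probability at least $1-(2\rho^2+\log2)/\log M$. If $\log M\ge4\rho^2+2\log2$, this gives $R^*(K)\ge\frac12(\rho/10)^2>\kappa$, which is false. Hence $\log M\le1026\kappa$. A maximal $\rho$-separated set covers $K$ at radius $\rho$, so
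\[
\cM(K,\rho/5)\le e^{1026\kappa}\cM(K,\rho).
\]

\emph{Ruzsa's covering argument} \cite{ruzsa}. Let $X_0\subseteq K$ be maximal subject to $x-x'\notin\frac14L+\frac\rho4B$ for distinct $x,x'\in X_0$. Let $A$ be a largest $\rho$-separated subset of $K$. The points $x+y/4$, with $x\in X_0$ and $y\in A$, are distinct and $\rho/4$-separated, and they lie in $\frac54K$. Therefore
\[
\#X_0\cdot\cM(K,\rho)\le\cM(\tfrac54K,\rho/4)=\cM(K,\rho/5),
\]
so $\#X_0\le e^{1026\kappa}$. Maximality gives $K\subseteq X_0+\frac14L+\frac\rho4B$. Taking differences, $L\subseteq(X_0-X_0)+\frac12L+8\sqrt\kappa B$.
\end{proof}

\begin{lemma}[Doubling toolkit]\label{lem:toolkit}
Let $T$ be finite and symmetric, let $L=\conv T$ be $k$-doubling, and put $\eps:=\sqrt k$.
\begin{enumerate}
\item For each integer $i\ge1$, $L\subseteq X_i+2^{-i}L+2\eps B$ for some $X_i$ with $\#X_i\le e^{ik}$.
\item For each integer $i\ge1$, $\cM(L\cap2^i\eps B,\,16\eps)\le e^{ik}$.
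\item If $P$ projects onto the orthogonal complement of a $9k$-spanner of $T$, then $PL\subseteq2^{10}kB$ and $\cM(PL,6\eps)\le(3^{11}k)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part (1).} Iterate the definition, with $X_i:=X+\frac12X+\dots+2^{1-i}X$.

\emph{Part (2).} For $i\le3$ the set has diameter at most $16\eps$, so assume $i\ge4$, and put $s:=2^i\eps$. Part (1) gives
\[
\cM(L,8\eps)\le e^{ik}\cM(2^{-i}L,4\eps)=e^{ik}\cM(L,4s).
\]
Add a $16\eps$-separated subset of $L\cap sB$ to a $4s$-separated subset of $L$. The sums are distinct and form a $16\eps$-separated subset of $2L$. Hence
\[
\cM(L\cap sB,16\eps)\,\cM(L,4s)\le\cM(2L,16\eps)=\cM(L,8\eps).
\]
Combine the two displays.

\emph{Part (3).} A ball of radius $64\eps$ and dimension at least $9k/2$ has a $16\eps$-separated subset of size at least $4^{9k/2}>e^{6k}$. By part (2), $L$ contains no such centered ball. Lemma~\ref{lem:spanner} then bounds the radius of $PL$ by $192\eps\sqrt{9k+1}\le2^{10}k$. Part (1) with $i=\lceil10+\frac12\log_2k\rceil$ now gives $PL\subseteq PX_i+3\eps B$. So $\cM(PL,6\eps)\le e^{ik}\le(3^{11}k)^k$.
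\end{proof}

\subsection{The Width of a Doubling Polytope}

\begin{prop}[Doubling implies small width]\label{prop:width}
Let $T$ be finite and symmetric with $\log\#T\le\ell$, where $\ell\ge1$, and let $L=\conv T$ be $k$-doubling. With $J:=\lceil\log_2(2+\min\{k,\ell\})\rceil$,
\[
f_1(L)\le C\bigl(\ell+kJ\sqrt{\log2J}\bigr).
\]
\end{prop}

\begin{proof}
For the projection $P$ of Lemma~\ref{lem:toolkit}(3) we have $f_1(L)\le9k/2+f_1(PL)$, and $PL$ is again $k$-doubling. We may therefore assume that $L\subseteq2^{10}kB$. Put $\eps:=\sqrt k$ and $\omega:=w(L\cap\eps B)$.

\emph{Reduction to one scale.} We claim that
\begin{equation}\label{eq:onescale}
f_1(\lambda L)\le Ck+16\lambda\omega\qquad\text{for }\tfrac1{32}\le\lambda\le1 .
\end{equation}
Let $F$ be a maximal $16\eps$-separated subset of $L$. Each $u\in L$ is $y+v$ with $y\in F$ and $v\in2L\cap16\eps B\subseteq16(L\cap\eps B)$. Also $|u|^2\ge|y|^2/2-256k$. Hence
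\[
f_1(\lambda L)\le\E\max_{y\in F}\Bigl(\ip Z{\lambda y}-\frac{|\lambda y|^2}4\Bigr)+128k+16\lambda\omega .
\]
By Jensen's inequality, the expected maximum is at most $4\log\sum_{y\in F}e^{-\lambda^2|y|^2/32}$. Split $F$ into dyadic shells and apply Lemma~\ref{lem:toolkit}(2). The sum is at most
\[
e^k+\sum_{i\ge2}\exp\bigl(ik-\lambda^24^{i-1}k/32\bigr)\le e^{Ck},
\]
which proves \eqref{eq:onescale}.

\emph{Halving.} Take $i:=\lceil\log_2(64J)\rceil$ and $q:=\lceil k/\ell\rceil$, so that $q\ell\le k+\ell$ and $q2^J\ge k$. Apply Proposition~\ref{prop:halving} to the cover in Lemma~\ref{lem:toolkit}(1), which has $\eta=2^{-i}$ and radius $2\eps$. Since $2J\eta\le\frac1{32}$, for every $a\le1$ we get
\[
f_a(L)\le Ca(\ell+kJ\log2J)+\frac{CkJ}a+f_1(L/32).
\]
Choose $a:=(\log2J)^{-1/2}$. Then \eqref{eq:local} and \eqref{eq:onescale} give
\[
\omega\le\frac k{2a}+f_a(L)\le C\bigl(\ell+kJ\sqrt{\log2J}\bigr)+\frac\omega2 .
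\]
Absorb $\omega/2$ into the left side, and use \eqref{eq:onescale} with $\lambda=1$.
\end{proof}

\subsection{The Estimator}

The additive term $\ell$ in Proposition~\ref{prop:width} is too large when the polytope has many more vertices than its risk can pay for. The estimator discards the surplus.

Let $T_0$ be the list of points. If $\diam K\le1$, output any point of $T_0$. Otherwise do the following for $k=1,2,4,\dots$
\begin{enumerate}
\item Compute a $9k$-spanner $E_k$ of $T_0-T_0$, and let $P_k$ project onto $E_k^\perp$.
\item Greedily choose $T_k\subseteq T_0$ whose projections are distinct and form a maximal $6\sqrt k$-separated subset of $P_kT_0$.
\item If $\#T_k\le(3^{11}k)^k$, stop and output the projection of $Y$ onto $\cC:=E_k+\conv T_k$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
The loop stops at the latest when $3^{11k}\ge N$. The final projection is a convex quadratic program, which is solvable in polynomial time \cite{ktk}. It is $1$-Lipschitz in $Y$, so rounding $Y$ is harmless.

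Testing two points on a diameter of $K$ gives $R^*(K)\ge c\min\{\diam^2K,1\}$. This settles the case $\diam K\le1$, and in the other case it gives $R^*(K)\ge c$. Let $k_*$ be the least power of two that is at least $C_0(1+R^*(K))$. Then $k_*\le CR^*(K)$.

By Lemmas~\ref{lem:ruzsa} and~\ref{lem:toolkit}(3), the loop stops at some $k\le k_*$. Every point of $T_0$, and hence every point of $K$, is within $6\sqrt k$ of $\cC$. Put $L':=\conv(T_k-T_k)$. Lemma~\ref{lem:offset}(2) gives
\[
\E|\widehat\theta-\theta|^2\le288k+4f_1(E_k+L')\le Ck_*+4f_1(P_kL').
\]

Since $\conv T_k\subseteq K$, its minimax risk is at most $R^*(K)$. By Lemma~\ref{lem:ruzsa}, $L'$ is $k_*$-doubling, and so is $P_kL'$. Proposition~\ref{prop:width} applies to $P_kL'$ with
\[
\ell:=\min\{2\log N,\ 2k_*(13+\log k_*)\},\qquad J:=\lceil\log_2(2+\min\{k_*,\ell\})\rceil .
\]
If $\ell>k_*$, then $J\ge\log_2(2+k_*)$. So in every case $\ell\le Ck_*J$. The risk is therefore at most $Ck_*J\sqrt{\log2J}$, and $J\le C\Lambda$.
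\end{proof}

\section{The Price of Computation}\label{sec:hard}

The \emph{bipartite planted clique problem} used here asks one to distinguish two laws on $n^3\times n^{15}$ binary matrices. Under the null law the entries are independent fair bits. Under the planted law, a uniformly random $n\times n^6$ submatrix is then overwritten with ones. Each side of the submatrix is polynomially smaller than the square root of the corresponding side of the matrix. The \emph{advantage} of a test is the difference between its two acceptance probabilities. We use two hypotheses.
\begin{enumerate}
\item[(P)] No randomized polynomial-time test has advantage at least a positive constant for all large $n$.
\item[(Q)] No randomized test running in time $n^{O(\sqrt{\log n})}$ has advantage at least $1/\log n$ for all large $n$.
\end{enumerate}
Hypothesis (P) is a case of the bipartite planted clique conjecture of Brennan and Bresler \cite{bb}. Hypothesis (Q) is a quantitative strengthening of it. For comparison, exhaustive search takes time $n^{O(\log n)}$, and for the ordinary planted clique problem time $n^{o(\log n)}$ is conjectured to be insufficient \cite{mrs}.

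\begin{theorem}[Hardness]\label{thm:hard}
Under \textup{(P)}, no randomized polynomial-time estimator has bounded ratio. Under \textup{(Q)}, none has ratio at most $c\log\log N$ for all large $N$, where $c>0$ is universal. Both statements remain true if only symmetric polytopes are considered.
\end{theorem}

\subsection{The Hybrid Instances}

Let $n$ be large, and let $1\le J\le\frac12\log_2\log n$. Use the forest of Section~\ref{sec:tree} with
\[
b:=2,\qquad k:=n^2\lceil\log n\rceil^3,\qquad m_0:=200\lceil\log_2n\rceil .
\]
Then $m_J\le C\log^{3/2}n$. Put $\sigma:=1$ and
\[
d:=n^3,\qquad s:=n^5,\qquad\gamma^2:=\frac k{6d},\qquad\delta_j:=\frac{m_j}{6k}=\frac{d\gamma^2}{r_j^2}.
\]

\emph{Planted nodes.} Each level has $s$ \emph{active} nodes. At level $0$ they are the first $s$ roots. Suppose that the active nodes of level $i-1$ are given. Among the $2^{m_i/2}$ children of each of them, reserve $n^{10}$ disjoint \emph{blocks} of $2^{m_i/4}$ nodes. This gives $n^{15}$ blocks in all. Choose a uniformly random \emph{candidate} in each block, and choose a uniformly random set of $n^6$ blocks. The candidates of the chosen blocks form the planted set $S_i$.

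For each active node of level $i-1$, its first child in $S_i$ becomes active. If it has none, its first child becomes active and we say that the construction fails. Failure at some level has probability at most $Js(1-n^{-5})^{n^6}=o(1)$.

\emph{Data.} Independently of the planted sets, draw independent spikes $w_i\sim N(0,\delta_iI_d)$ for $1\le i\le J$, a vector $g_v\sim N(0,I_d)$ for each node $v$, and the noise $Z$. Put
\[
\theta_i:=\frac{r_i}{\sqrt d}\,w_i\sim N(0,\gamma^2I_d),\qquad\theta^*:=\sum_{i=1}^J\theta_i,\qquad Y:=\theta^*+Z .
\]
For $0\le j\le J$, let $\sH_j$ be the joint law of $Y$ and the vectors
\[
A_v:=\begin{cases}g_v+w_i&\text{if }v\in S_i\text{ for some }1\le i\le j,\\ g_v&\text{otherwise.}\end{cases}
\]
The polytope $K\subset\R^d$ is the image of the tree body under $e_v\mapsto A_v/\sqrt d$. It is symmetric and is given by $N:=2^{m_J+1}$ points.

\begin{lemma}[One level]\label{lem:level}
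For each $1\le j\le J$, a randomized map running in time polynomial in $N$ sends the null law to within $O(n^{-15})$ of $\sH_{j-1}$, and the planted law to within $O(n^{-15})$ of $\sH_j$, in total variation.
\end{lemma}

\begin{proof}
\emph{The observation.} Put $Y_j:=\theta_j+Z\sim N(0,(1+\gamma^2)I_d)$. Gaussian conditioning gives $w_j=h+\xi$, where
\[
h:=\frac{\sqrt d}{r_j}\cdot\frac{\gamma^2}{1+\gamma^2}\,Y_j,\qquad
\xi\sim N\Bigl(0,\frac{\delta_j}{1+\gamma^2}I_d\Bigr),
\]
and $\xi$ is independent of $Y_j$. The map samples $Y_j$ and computes $h$. Except with probability $e^{-cd}$ we have $|Y_j|^2\le2(1+\gamma^2)d$, and then
\[
|h|^2\le2\delta_j\gamma^2d=\frac{m_j}{18}.
\]
The vector $\xi$ will come from the input matrix.

\emph{From bits to Gaussians.} Draw a chi-square variable $\chi$ with $d$ degrees of freedom, and put $\tau^2:=\delta_j\chi/((1+\gamma^2)n)$. Except with probability $e^{-cd}$ we have $\tau^2\le C\log^{-3/2}n$; on the exceptional event the map may do anything. Let $\varphi$ be the standard normal density. Let $p_1$ be the density of $N(\tau,1)$ conditioned to lie within $1/(4\tau)$ of $\tau$. For small $\tau$ we have $p_1\le2\varphi$, so $p_0:=2\varphi-p_1$ is a density.

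Replace each one in the input by a sample from $p_1$, and each zero by a sample from $p_0$. A fair bit becomes exactly $N(0,1)$. A planted one becomes $N(\tau,1)$ up to an error $2e^{-1/(32\tau^2)}=n^{-\omega(1)}$ in total variation.

\emph{Rotation.} Multiply the matrix on the left by a uniformly random orthogonal matrix $O$. The Gaussian noise keeps its law and is independent of $(O,\tau)$. If $R$ is the set of planted rows, the planted columns acquire the common mean $\xi:=\tau O\mathbf 1_R$. This vector has a uniform direction and squared norm $\delta_j\chi/(1+\gamma^2)$, so it has the required Gaussian law.

\emph{Placement.} Generate the other levels, and the vectors $\theta_i$ with $i\ne j$, as in $\sH_{j-1}$. This determines the blocks of level $j$. Choose their candidates, and give the candidate of block $l$ the $l$th column plus $h$. Give every other node of level $j$ a fresh standard Gaussian vector. Output these vectors together with $Y:=Y_j+\sum_{i\ne j}\theta_i$.

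\emph{Comparison.} A planted column now produces a standard Gaussian vector plus $h+\xi=w_j$, as in $\sH_j$. The only remaining discrepancy is that each unplanted block contains one $N(h,I_d)$ vector at a uniformly random position. Given $Y_j$, the chi-square divergence of such a block from a block of standard Gaussian vectors is
\[
\frac{e^{|h|^2}-1}{2^{m_j/4}}\le2^{m_j/10-m_j/4}\le n^{-60},
\]
because $m_j\ge400\log_2n$. Each block thus contributes at most $n^{-30}$ in total variation, and there are $n^{15}$ blocks. Under the null law every block is unplanted, which gives $\sH_{j-1}$.
\end{proof}

The last hybrid is, up to a negligible error, a denoising problem with small minimax risk.

\begin{lemma}[The last hybrid]\label{lem:last}
Under $\sH_J$, with probability $1-o(1)$,
\[
R^*(K)\le Ck,\qquad\dist(\theta^*,K)=o(1),\qquad|\theta^*|^2\ge Jk/12 .
\]
\end{lemma}

\begin{proof}
Let $G$ be the matrix with columns $g_v$. Then
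\[
K\subseteq\operatorname{span}(w_1,\dots,w_J)+GK_0/\sqrt d .
\]
For large $n$, both $W$ and $8k$ are at most $\sqrt{kd}$. By Lemma~\ref{lem:image}(1), with probability $1-o(1)$ the set $GK_0/\sqrt d$ is covered by $e^{5k}$ balls of radius $4\sqrt k$. Lemma~\ref{lem:offset}(3) gives $R^*(K)\le J+72k$.

Let $\theta\in K$ be the average of the points that correspond to the $s$ active leaves. Their root paths are disjoint. Unless the construction fails,
\[
\theta-\theta^*=\sum_{j=0}^J\frac{r_j}{s\sqrt d}\sum_{v\text{ active at level }j}g_v .
\]
The right side has mean squared norm $\sum_jr_j^2/s\le2k^2/s=o(1)$. Finally, $\theta^*\sim N(0,J\gamma^2I_d)$ and $J\gamma^2d=Jk/6$, which gives the last claim.
\end{proof}

\subsection{From an Estimator to a Test}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose that a polynomial-time estimator has ratio at most $c_1J$ at this value of $N$, where $c_1$ is a small universal constant. Run it on $(K,Y)$, reject if $\widehat\theta=0$, and otherwise put $u:=\widehat\theta/|\widehat\theta|$. Accept if, at some level $j\ge1$, the $s$ largest values of $\ip u{A_v}$ have average at least $n^{1/4}$.

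\emph{The first hybrid.} Level $j$ has at most $2^{sm_j}$ subsets of size $s$. By (G1) and a union bound, with probability $1-o(1)$ every such subset $F$, at every level, satisfies
\begin{equation}\label{eq:noise}
\Bigl|\frac1s\sum_{v\in F}g_v\Bigr|\le\sqrt{d/s}+2\sqrt{m_j}\le\log n .
\end{equation}
Under $\sH_0$ the test therefore rejects with probability $1-o(1)$, whatever the estimator outputs.

\emph{The last hybrid.} Condition on everything except $Z$, and assume the conclusions of Lemma~\ref{lem:last}. The law of $Y$ is then within $o(1)$ in total variation of $N(\theta,I_d)$, for some $\theta\in K$ with $|\theta-\theta^*|=o(1)$. At this $\theta$ the risk is at most $Cc_1Jk$. If $c_1$ is small enough, Markov's inequality gives $|\widehat\theta-\theta^*|\le|\theta^*|/2$ with probability at least $0.9-o(1)$.

On that event $\ip u{\theta^*}\ge|\theta^*|/2$. So some level $j$ has $\ip u{\theta_j}\ge|\theta^*|/(2J)\ge\frac17\sqrt{k/J}$, and hence
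\[
\ip u{w_j}=\frac{\sqrt{dm_j}}k\,\ip u{\theta_j}\ge\frac17\sqrt{\frac d{kJ}}\ge n^{1/3}.
\]
By \eqref{eq:noise}, any $s$ nodes of $S_j$ make the test accept. Under $\sH_J$ it therefore accepts with probability at least $2/3$ for large $n$.

\emph{Conclusion.} Choose $j$ uniformly from $\{1,\dots,J\}$, apply the map of Lemma~\ref{lem:level} to the input matrix, and run the test. The differences between consecutive hybrids telescope. The resulting planted clique test has advantage at least $1/(2J)$ and runs in time polynomial in $N$.

If the ratio is bounded, take $J$ to be a large constant. Then $N=n^{O(1)}$, contradicting (P). For the second statement take $J:=\lfloor\frac12\log_2\log n\rfloor$. Then $N=n^{O(\sqrt{\log n})}$, $\log\log N\le3J$ and $1/(2J)\ge1/\log n$. A ratio of at most $(c_1/3)\log\log N$ would contradict (Q).
\end{proof}

\begin{remark}[Precision]
The reduction was described with real samples. It suffices to generate them to polynomially many bits, as in \cite{mw}. Rounding the vectors $A_v$ moves $K$ by $o(1)$ in Hausdorff distance, which affects neither Lemma~\ref{lem:last} nor the test.
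\end{remark}

The two problems have the same source of difficulty. A cover of the tree body pays for all its levels from one budget, while the noise can be fitted at each level separately. The halving bound shows that no polytope separates entropy from width by more than this tree does. For the Geometric Lemma the two bounds match. For estimation they differ by a factor $\sqrt{\log\log\log N}$, which enters only through the passage from local to global entropy in Proposition~\ref{prop:width}. We do not know whether that factor is necessary.

\begin{thebibliography}{99}\small
\bibitem{ams} S. Artstein, V. Milman and S. J. Szarek. Duality of metric entropy. \emph{Ann. of Math.} 159 (2004).
\bibitem{ak} B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. System Sci.} 74 (2008).
\bibitem{bellec} P. C. Bellec. Localized Gaussian width of $M$-convex hulls with applications to Lasso and convex aggregation. \emph{Bernoulli} 25 (2019).
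\bibitem{bb} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT} (2020).
\bibitem{bbh} M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT} (2018).
\bibitem{chatterjee} S. Chatterjee. A new perspective on least squares under convex constraint. \emph{Ann. Statist.} 42 (2014).
\bibitem{cm} B. Chazelle and J. Matou\v sek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{J. Algorithms} 21 (1996).
\bibitem{gao} F. Gao. Metric entropy of convex hulls. \emph{Israel J. Math.} 123 (2001).
\bibitem{gordon} Y. Gordon. Some inequalities for Gaussian processes and applications. \emph{Israel J. Math.} 50 (1985).
\bibitem{gvv} A. Gupte, N. Vafa and V. Vaikuntanathan. Sparse linear regression and lattice problems. \emph{TCC} (2024).
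\bibitem{ktk} M. K. Kozlov, S. P. Tarasov and L. G. Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Comput. Math. Math. Phys.} 20 (1980).
\bibitem{lrs} T. Liang, A. Rakhlin and K. Sridharan. Learning with square loss: localization through offset Rademacher complexity. \emph{COLT} (2015).
\bibitem{lifshits} M. A. Lifshits. Bounds for entropy numbers for some critical operators. \emph{Trans. Amer. Math. Soc.} 364 (2012).
\bibitem{ll} M. Lifshits and W. Linde. Compactness properties of weighted summation operators on trees: the critical case. \emph{Studia Math.} 206 (2011).
\bibitem{mw} Z. Ma and Y. Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.} 43 (2015).
\bibitem{mrs} P. Manurangsi, A. Rubinstein and T. Schramm. The strongish planted clique hypothesis and its consequences. \emph{ITCS} (2021).
\bibitem{ms} V. D. Milman and S. J. Szarek. A geometric lemma and duality of entropy numbers. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1745, Springer (2000).
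\bibitem{neykov23} M. Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Trans. Inform. Theory} 69 (2023).
\bibitem{neykovtype} M. Neykov. Polynomial-time near-optimal estimation over certain type-2 convex bodies. Preprint.
\bibitem{neykovsym} M. Neykov. Fast near-optimal estimation over symmetric norm balls. arXiv:2606.01554 (2026).
\bibitem{pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique (1980--1981).
\bibitem{rwy} G. Raskutti, M. J. Wainwright and B. Yu. Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls. \emph{IEEE Trans. Inform. Theory} 57 (2011).
\bibitem{ruzsa} I. Z. Ruzsa. An analog of Freiman's theorem in groups. \emph{Ast\'erisque} 258 (1999).
\bibitem{tsybakov} A. B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer (2009).
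\bibitem{wang} S. Wang. The minimax rate of denoising flows on trees. arXiv:2609.14091 (2026).
\bibitem{zwj} Y. Zhang, M. J. Wainwright and M. I. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT} (2014).
\end{thebibliography}

\end{document}
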